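\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rm}{\mathbb{R}^3_-}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sd}{\mathsf{s}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\Lh}{\Lambda^{1/2}}
\newcommand{\jp}[1]{\langle #1\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

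\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}

\begin{document}

\title[Gravity waves with vorticity and the rigid lid flow]{Regularity for $3$d gravity waves with vorticity\\ up to the lifespan of the rigid lid flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $3$d free boundary Euler equations with gravity in infinite depth, for data that are small in an unweighted Sobolev space and have vorticity of size $\e_1$. Ginsberg and Pusateri proved regularity up to times $\e_1^{-1+}$ for localized data whose vorticity vanishes on the surface. We remove both hypotheses and the loss in the exponent, and we identify the constant in the time scale. As $\e_1\to0$, the solution exists up to time $\tau/\e_1$ for every $\tau$ smaller than the lifespan $T_*$ of an Euler flow under a rigid lid. The initial vorticity of that flow is the given one, rearranged by the total drift of the waves. The vorticity follows the rigid lid flow on this whole range, and if $T_*<\infty$ it ceases to be $O(\e_1)$ at time $T_*/\e_1$.

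We also prove a lower bound on the lifespan which is uniform in the data, and in which the vorticity enters mainly through its maximum. Both results come from a reduction of the problem to a Craik--Leibovich equation in a half-space, with a drift that is integrable along particle paths.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\begin{quote}\tableofcontents\end{quote}

\section{Introduction}

An ideal fluid under gravity, filling the domain $\D_t=\{(x,y)\in\R^2\times\R: y<h(t,x)\}$, obeys
\begin{subequations}\label{euler}
\begin{alignat}{2}
&(\pa_t+v\cdot\nabla)v=-\nabla p-e_3,\qquad \div v=0,&&\qquad\text{in }\D_t,\\
&p=0,\qquad \pa_th=v\cdot(-\nabla h,1),&&\qquad\text{on }\pa\D_t.
\end{alignat}
\end{subequations}
Small data with $\omega:=\curl v=0$ lead to global solutions \cite{GMS,Wu,IPT}. Ginsberg and Pusateri \cite{GP} considered small data in weighted Sobolev spaces with a vorticity of size $\e_1$ that vanishes on the surface. They showed that the solution stays regular for a time $\e_1^{-1+}$, however small $\e_1$ is compared to the waves.

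The vorticity needs a time of order $1/\e_1$ to act on itself. Their interval therefore ends before this effect is seen, and an interval of length $c/\e_1$ with $c$ small would only show its beginning. Here we go through the nonlinear regime of the vorticity. An informal version of our result follows; the precise statements are Theorems \ref{thmA} and \ref{thmB}.

\begin{theorem}\label{thmintro}
Let $(h_0,v_0)$ be small in a sufficiently regular unweighted Sobolev space. No condition is imposed on $\omega_0$ at the surface.

\emph{(i)} Let $v_0=v_0^\flat+\e_1v_*$, where $h_0$, $v_0^\flat$ and $v_*$ are fixed and $\curl v_0^\flat=0$. Then the lifespan $T_{\e_1}$ of the solution of \eqref{euler} satisfies
\begin{equation}\label{intro1}
\liminf_{\e_1\to0}\ \e_1T_{\e_1}\ \geq\ T_*.
\end{equation}
Here $T_*\in(0,\infty]$ is the lifespan of the Euler flow in a fixed half-space whose initial vorticity is $\curl v_*$, transported by the irrotational solution from $t=0$ to $t=\infty$. This flow describes $\omega/\e_1$ for $0<\e_1t<T_*$, and if $T_*<\infty$ then $\omega/\e_1$ becomes unbounded as $\e_1t$ approaches $T_*$.

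\emph{(ii)} For all small data, and $0<\beta<1$, the lifespan is at least
\begin{equation}\label{intro2}
\bar c\,\min\big\{\mu^{-1},\ \|\omega_0\|_{L^2}^{-5/4}\big\},\qquad
\mu:=\|\omega_0\|_{L^\infty}\log\Big(e+\frac{\|\omega_0\|_{L^2\cap C^\beta}}{\|\omega_0\|_{L^\infty}}\Big).
\end{equation}
\end{theorem}

The time \eqref{intro2} is at least $c/\|\omega_0\|_{L^2\cap C^\beta}$, hence at least $c/\e_1$ in the setting of \cite{GP}. It is longer by a power when the vorticity is spread out or oscillates. By (i), $\e_1T_{\e_1}\to\infty$ whenever the rigid lid flow is global, for instance for axisymmetric data without swirl (Corollary \ref{coraxi}).

Let us also say what is not proved. The constant $T_*$ is the exact threshold for $\omega=O(\e_1)$, but we do not show that the free boundary solution becomes singular near $T_*/\e_1$. We do not know whether the second term in the minimum \eqref{intro2} can be dropped. The number of derivatives we use is large. Finally, the decay rate $t^{-1}$ obtained in \cite{GP} has no analogue without weights, and it is replaced by space-time bounds.

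\subsection{Previous results}
We only mention the works closest to ours, and refer to \cite{GP,IPT} for more background.

\smallskip
{\it Local well-posedness}. For the rotational problem under the Taylor sign condition see \cite{Li,CS,ShZ,WZZZ,IPTT}, and Zhang--Zhang \cite{ZZ} for infinite depth.

\smallskip
{\it Irrotational solutions}. Global regularity for small localized data is due to Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu}. Without weights, Zheng \cite{Zh1} proved almost global existence; the obstruction is the logarithmic failure of the $L^2_tL^\infty_x$ Strichartz estimate in the plane, see \cite{MS}. Very recently Ifrim, Pineau and Tataru \cite{IPT} proved global existence without weights, and at low regularity, by interaction Morawetz estimates. The case $\omega_0=0$ of our result is a high regularity version of their theorem. We obtain it by a different argument and do not use \cite{IPT}.

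\smallskip
{\it Solutions with vorticity}. Besides \cite{GP}, see the earlier paper of Ginsberg \cite{Gin}. Lifespans $c/\e_1$ were proved for Euler--Maxwell and Euler--Korteweg systems by Ionescu--Lie \cite{IoLie} and Sun \cite{Sun}, in settings where the waves decay at an integrable rate. Rigid lid limits have been studied for irrotational water waves \cite{Mes} and for shallow water models \cite{Mel}. The transport of vorticity by the Stokes drift is the basis of the formal theories of Craik--Leibovich \cite{CrLe} and Andrews--McIntyre \cite{AnMc}.

\smallskip
{\it Sources of the method}. The displacement $Z$ in \eqref{defZ} is the field used in the normal form of \cite{GP} for the vorticity; we use it as a change of coordinates, in the spirit of \cite{AnMc}. The paralinearization follows ideas of \cite{AM,ABZ,WZZZ}, and the cubic correction of the energy follows \cite{HITW,DIPP,Zh1}. The weight in Section \ref{secvort} is a version of Alinhac's ghost weight \cite{Al}.

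\section{Strategy and main propositions}

\subsection{Set-up and main ideas}
As in \cite{GP}, write $v=v_{ir}+v_\omega$, where $v_{ir}=\nabla\psi$ with $\psi$ harmonic, and $v_\omega$ is tangent to the surface. Let
\[
\varphi=\psi|_{\pa\D_t},\qquad u=u_+=h+i\Lh\varphi,\qquad u_-=\bar u,\qquad \Lambda=|\nabla_x|.
\]
The proof has three ingredients.

\begin{itemize}
\item {\it A cubic energy estimate}. High Sobolev norms grow at a rate which is quadratic in the amplitude of the waves, and linear in the gradient of the rotational velocity. By the Strichartz estimates they grow at most like a small power of time.

\item {\it Uniform bounds for the waves}. For every $L\geq 1$ a free wave is the sum of a function of size $\sqrt L$ in $L^2_tL^\infty_x$ and a function of size $2^{-L}$ in $L^4_{t,x}$. At frequency $\lambda$ we take $L\approx\log\lambda$. We apply the energy estimate to the first piece, and treat the second by estimates which may lose any fixed power of $\lambda$. This turns the growth in time into a small loss of derivatives.

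\item {\it Mean coordinates}. Once the oscillating displacement of the particles is subtracted, the vorticity solves the Euler equation in a half-space with an additional drift. The drift is quadratic in the waves. Its maximum need not be integrable in time, but the drift is integrable along each particle path, because the waves move faster than the particles.
\end{itemize}

\subsection{Coordinates and function spaces}
On $\Rm=\R^2_x\times\{z<0\}$ define
\[
H=e^{z\Lambda}h,\quad \Theta(x,z)=(x,z+H),\quad J=1+\pa_zH,\quad \bJ=J\,D\Theta^{-1},\quad \bM=\bJ\,D\Theta^{-T}.
\]
We identify functions on $\D_t$ with their compositions with $\Theta$. From now on $\nabla$, $\div$, $\curl$ and $\pa_t$ refer to the flat variables, except that $\omega$ is always the physical vorticity. The physical gradient is $\nabla^h=D\Theta^{-T}\nabla$, and $J\nabla^h\cdot Y=\div(\bJ Y)$. The material derivative is
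\[
\mathbf D_t=\pa_t+\tilde v\cdot\nabla,\qquad \tilde v=D\Theta^{-1}(v-\pa_t\Theta).
\]
The horizontal components of $\tilde v$ are those of $v$, and $\tilde v_3=0$ at $z=0$. The mean coordinates are given by
\begin{equation}\label{defZ}
Z=\nabla\Lambda^{-1}H,\qquad \Xi=\Theta-Z=(x-\nabla_x\Lambda^{-1}H,\ z),\qquad \Psi=\Xi\circ\Theta^{-1}:\D_t\to\Rm .
\end{equation}
The {\it mean vorticity} $W$ is the push-forward of the two-form $\omega$, that is, $W\circ\Psi=(\det D\Psi)^{-1}D\Psi\,\omega$. The {\it mean velocity} $\sv\in L^2(\Rm)$ is defined by
\[
\curl\sv=W,\qquad\div\sv=0,\qquad\sv_3|_{z=0}=0.
\]
The vorticity two-form is transported by $v$, and $\mathbf D_t\Theta=v$. Therefore
\begin{equation}\label{CL}
\pa_tW+\mathcal L_bW=0,\qquad \mathcal L_bW:=b\cdot\nabla W-W\cdot\nabla b+W\div b,\qquad b\circ\Xi=v-\mathbf D_tZ.
\end{equation}
The field $b$ is tangent to $\{z=0\}$. We call $\sd:=b-\sv$ the {\it drift}.

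We write $\|g\|_{j,p}$ for the $W^{j,p}(\R^2)$ norm, and for $\sum_{|\alpha|\leq j}\sup_z\|\pa^\alpha g\|_{L^p_x}$ if $g$ is defined on $\Rm$. For a norm $\Y$ in $x$ or in $(t,x)$ we set
\[
\|g\|_{\ell^1_j\Y}=\sum_{l\in\mathbb Z}\jp{2^l}^j\|P_lg\|_{\Y},
\]
where $P_l$ are the Littlewood--Paley projections in $x$.

\subsection{Initial data and main theorems}
Fix any integer $N_1\geq10$. We use integers
\[
r\ll k\ll k_1\ll k_2\ll s,\qquad k\geq N_1,\qquad N\geq202s,
\]
where $r$ is a large absolute constant and each of the others is large in terms of the preceding ones. The constants $\bar\e,\bar c,c_0>0$ are small in terms of these.

Like \cite{GP}, we rely on the standard local theory \cite{ZZ,Li,CS,ShZ,WZZZ,IPTT}, which we use in the following form. Data $(h_0,v_0)\in H^N\times H^N$, with $v_0$ divergence free, which are small in $H^6\times H^6$ (so that the Taylor sign condition holds) have a unique solution. It is continuous in $H^N\times H^N$, exists for a time bounded below in terms of the norm of the data, and depends continuously on the data in $H^{N-1}\times H^{N-1}$. The energy $\mathcal H=\|h\|_{L^2}^2+\|v\|_{L^2(\D_t)}^2$ is conserved. We consider $t\geq0$; negative times follow by reversibility.

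\begin{theorem}\label{thmA}
Let $(h_0,v_0^\flat)$ be irrotational data with $\|h_0\|_{H^N}+\|v_0^\flat\|_{H^N}\leq\bar\e/2$. The corresponding solution, with boundary variable $u^\flat$, is global. Its Lagrangian flow converges in $C^6$, as $t\to\infty$, to a volume preserving diffeomorphism $\mathcal X:\D_0\to\Rm$.

Let $v_*\in H^N(\D_0)$ be any divergence free field, with vorticity $\omega_*$. Let $\sv^E\in C([0,T_*);H^5(\Rm))$ be the maximal solution of the incompressible Euler equations with
\[
\sv_3^E|_{z=0}=0,\qquad W^E:=\curl\sv^E,\qquad W^E(0)=(D\mathcal X\,\omega_*)\circ\mathcal X^{-1}.
\]
Then the lifespan $T_{\e_1}$ of the solution of \eqref{euler} with data $(h_0,v_0^\flat+\e_1v_*)$ satisfies \eqref{intro1}. For $0<\tau_0<\tau<T_*$ we have, as $\e_1\to0$,
\begin{equation}\label{conv}
\sup_{0\leq\e_1t\leq\tau}\|u(t)-u^\flat(t)\|_{H^{N_1}}\to0,\qquad
\sup_{\tau_0\leq\e_1t\leq\tau}\big\|\e_1^{-1}\omega(t)-W^E(\e_1t)\big\|_{H^2(\Rm)}\to0 .
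\end{equation}
If $T_*<\infty$, then $\int_0^{\min(T_{\e_1},T_*/\e_1)}\|\omega(t)\|_{L^\infty}\,dt\to\infty$.
\end{theorem}

\begin{theorem}\label{thmB}
Let $0<\beta<1$. If $\e_0=\|h_0\|_{H^N}+\|v_0\|_{H^N}$ is sufficiently small, the solution of \eqref{euler} exists up to the time \eqref{intro2}, with $\bar c$ depending also on $\beta$. Up to that time
\[
\|h(t)\|_{H^{N_1}}+\|v(t)\|_{H^{N_1}}\lesssim\e_0+\|\omega_0\|_{L^2}^{1/2},
\]
and the norms of $\omega(t)$ in $L^2$, $L^\infty$ and $L^2\cap C^\beta$ are bounded by constant multiples of their initial values.
\end{theorem}

\begin{cor}\label{coraxi}
If $h_0$ is radial and $v_0^\flat$, $v_*$ are axisymmetric without swirl in Theorem \ref{thmA}, then $\e_1T_{\e_1}\to\infty$.
\end{cor}

\begin{remark}
The constant $\bar c$ in Theorem \ref{thmB} cannot be made arbitrarily large. By a construction of OpenAI, presented in \cite[Theorem 1]{Zh2}, there is a divergence free $v^\sharp\in C_c^\infty(\R^3)$ whose Euler solution has unbounded gradient at a finite time $T^\sharp$. Fix $\e_1$ and take $h_0=0$, $v_0=\e_1v^\sharp(\cdot+de_3)$. Suppose the solutions existed up to time $2T^\sharp/\e_1$ with $\|h\|_{L^\infty}+\|v\|_{H^3}$ bounded as $d\to\infty$. After translating back, the vorticity equation makes $\omega$ compact in $C_tL^2_{loc}$. A subsequence then converges to an Euler solution in $L^\infty_tH^3(\R^3)$ with datum $\e_1v^\sharp$, which contradicts uniqueness. This remark is not used below.
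\end{remark}

\subsection{A priori assumptions}
Let $\|h_0\|_{H^N}+\|v_0\|_{H^N}\leq\e\leq\bar\e$, and let $\delta,\eta,T>0$ satisfy
\begin{equation}\label{par}
\delta\leq\e^2,\qquad\delta\leq\eta\leq\delta^{1/4},\qquad T\leq\delta^{-5/4},\qquad\eta^2T\leq c_0\log(1/\delta).
\end{equation}
Our only real assumption concerns the mean flow:
\begin{equation}\label{apV}
\|W(t)\|_{L^2}\leq\delta,\qquad\|\nabla\sv(t)\|_{L^\infty}\leq\eta^2 .
\end{equation}
Both main theorems are deduced in Section \ref{secvort} from the following continuation result. It is essential that $\eta^2T$ may be large.

\begin{theorem}\label{thmC}
Assume \eqref{par}. As long as $t\leq T$ and \eqref{apV} holds, the solution exists and satisfies
\[
\|u\|_{H^s}+\|v\|_{H^{N_1}}\lesssim\e,\qquad\|h\|_{H^N}+\|v\|_{H^N}\leq\e\delta^{-2},
\]
as well as the conclusions of Propositions \ref{propA}--\ref{propC} below, with $\rho\approx\e$.
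\end{theorem}

To prove it we assume \eqref{par}, and that on $[0,T]$ we have \eqref{apV} and the bootstrap bounds
\begin{equation}\label{apB}
\|u(t)\|_{H^s}\leq\rho:=K\e,\qquad\|W(t)\|_{H^{N-1}}\leq\delta^{-1}.
\end{equation}
Here $K$ is a large constant and $\bar\e$ is small in terms of $K$. These assumptions are in force until the end of Section \ref{secunif}. By interpolation $\|W\|_{H^s}\lesssim\delta_1:=\delta^{0.99}$. We define
\[
\se(t)=\delta_1\big(\delta_1+\|u(t)\|_{k_2,4}\big),\qquad \A(t)^2=\|u(t)\|_{r,\infty}^2+\eta^2+\se(t).
\]

\subsection{Main propositions}

\subsection*{Step 1: The rotational component}
Let $\pa_tu=\V(u)$ denote the irrotational water waves system,
\[
\pa_th=G(h)\varphi:=v_{ir}|_{z=0}\cdot(-\nabla h,1),\qquad
\pa_t\varphi=-h+\big(-\tfrac12|v_{ir}|^2+(v_{ir})_3\,G(h)\varphi\big)\big|_{z=0}.
\]
Let $\mathsf p=p+y$ and $\Pi=\nabla^h\mathsf p$. Denote by $\mathsf p_{ir}$, $\Pi_{ir}$ the same quantities for the state $(h,v_{ir})$. Finally let $b_\omega=(D\Psi\,v_\omega)\circ\Psi^{-1}$.

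\begin{prop}\label{propA}
We have $\pa_tu=\V(u)+i\Lh f$ with $f$ real, and for $j\leq k_1+10$
\begin{gather}
\|\nabla v_\omega\|_{H^j}+\|\nabla\sv\|_{H^j}\lesssim\delta_1,\qquad
\|v_\omega\circ\Xi^{-1}-\sv\|_{H^j}+\|b_\omega-\sv\|_{H^j}\lesssim\se,\label{A1}\\
\|\Lh f\|_{H^j}+\|\Pi-\Pi_{ir}\|_{H^j}+\|\pa_t(\Pi-\Pi_{ir})\|_{H^j}\lesssim\se.\label{A2}
\end{gather}
\end{prop}

\subsection*{Step 2: Dispersion and drift}
On $I\times\R^2$, with $I\subset[0,T]$ an interval and $L\geq1$, we use the norms
\[
\|g\|_{\mathcal T}=\sup_{|\dot{\mathsf x}|\leq\delta^{1/2}}\|g(t,\mathsf x(t))\|_{L^2_t},\qquad
\|g\|_{\mathcal S_L}=\inf_{g=g'+g''}\big(L^{-1/2}\|g'\|_{L^2_tL^\infty_x}+2^L\|g''\|_{L^4_{t,x}}\big).
\]
The supremum is over Lipschitz curves in $\R^2$. When $I$ is not indicated it is $[0,T]$.

\begin{prop}\label{propB}
For $\Y=L^3_tL^6_x$, $\mathcal T$ or $\mathcal S_L$ we have, uniformly in $L$,
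\[
\|u\|_{\ell^1_{k_1}L^4_{t,x}}+\|u\|_{\ell^1_{k+1}\Y}\lesssim\rho,\qquad
\int_0^T\se\,dt\lesssim\rho\,\delta^{1/25},\qquad\int_0^T\A^2dt\lesssim(\rho+c_0)\log(1/\delta).
\]
\end{prop}

\begin{prop}\label{propC}
There is a function $\sigma(t,x)\geq0$ such that
\begin{equation}\label{C1}
\sum_{|\alpha|\leq6}|\pa^\alpha\sd(t,x,z)|\lesssim\sigma(t,x)\lesssim\A(t)^2,\qquad\sigma(t,x+x')\leq e^{|x'|}\sigma(t,x).
\end{equation}
Regard $\sigma$ as a function on $\Rm$. If $X(t)$ is a trajectory of $b$, or is constant, then for every $I\subset[0,T]$
\begin{equation}\label{C2}
\int_I\sigma(t,X(t))\,dt\lesssim\|u\|_{\ell^1_k\mathcal T(I)}^2+\|u\|_{\ell^1_kL^3_tL^6_x(I)}^3+\int_I\se\,dt\lesssim\rho .
\end{equation}
\end{prop}

\subsection*{Step 3: Energy estimates}

\begin{prop}\label{propD}
For $t\in[0,T]$,
\[
\|u\|_{H^{N-1}}+\|h\|_{H^N}+\|v\|_{H^N}+\eta^{-1}\|W\|_{H^{N-1}}\lesssim\e\,\eta^{-1}\delta^{-1/2}.
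\]
\end{prop}

\subsection*{Step 4: Uniform bounds}

\begin{prop}\label{propE}
For $t\in[0,T]$ we have $\|u(t)\|_{H^s}\leq C\e$, with $C$ independent of $K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmC}]
For $K$ large, \eqref{apB} holds strictly at $t=0$, and Propositions \ref{propD} and \ref{propE} improve it by a factor of two. The bound for $\|v\|_{H^{N_1}}$ follows from \eqref{ell}, \eqref{A1} and the conservation of energy. The solution thus stays small in $H^6$ and bounded in $H^N$, and we conclude by continuity and the local theory.
\end{proof}

\subsection{Notation}
Implicit constants may depend on $r,k,k_1,k_2,s,N$, but not on $K,\e,\delta,\eta,T,L,\lambda$. Given an index $j$, we write $j'$ for a larger integer which depends only on $j$ and may change from line to line. Appendix \ref{app} contains the elliptic and linear estimates that we use. It also introduces {\it regular} maps of $u$. These include $\nabla Z$, $v_{ir}$, $\Pi_{ir}$ and $\V$, and their Taylor remainders obey H\"older's inequality with a loss of derivatives, see \eqref{taylor}.

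\section{Estimates for the rotational component}

In this section we prove Proposition \ref{propA}. Say that a function on $\Rm$ is {\it of wave type} if, for the relevant $j$, its derivatives up to order $j$ are bounded in $L^2_zL^4_x\cap L^\infty$ by $C\|u\|_{j',4}$. The trace and Sobolev inequalities give $\|v_\omega\|_{L^\infty_zL^4_x}\lesssim\|\nabla v_\omega\|_{L^2}$. Hence, for $g$ of wave type,
\begin{equation}\label{wavetype}
\|g\,v_\omega\|_{H^{j+1}}\lesssim\|u\|_{j',4}\|\nabla v_\omega\|_{H^j}.
\end{equation}
By \eqref{poisson}, the functions $\nabla Z$ (which includes $\nabla H$) and $\nabla\pa_tH=\nabla e^{z\Lambda}G(h)\varphi$ are of wave type. So are smooth functions of $\nabla Z$ vanishing at $0$. So is $\nabla v_{ir}$: apply \eqref{poisson} to $\nabla^2e^{z\Lambda}\varphi$, and note that $\|v_{ir}-\nabla e^{z\Lambda}\varphi\|_{H^j}\lesssim\|\nabla H\|_{H^j}\|u\|_{j',\infty}$ by \eqref{harm}.

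\subsection{Comparison with the mean velocity}
Let $Y^{(1)}$ and $Y^{(2)}$ be the push-forwards of $v_\omega$ by $\Psi$ as a one-form and as a two-form:
\[
Y^{(1)}\circ\Psi=D\Psi^{-T}v_\omega,\qquad Y^{(2)}\circ\Psi=(\det D\Psi)^{-1}D\Psi\,v_\omega .
\]
Then $\curl Y^{(1)}=W$, while $Y^{(2)}$ is divergence free and tangent to the boundary. With $\mathbb P$ the Leray projector of $\Rm$, this gives
\[
\sv=\mathbb PY^{(1)}=Y^{(2)}+\mathbb P(Y^{(1)}-Y^{(2)}).
\]
After composition with $\Xi$, each of $Y^{(1)},Y^{(2)},b_\omega$ differs from $v_\omega$ by $v_\omega$ times a matrix of wave type. So by \eqref{wavetype}
\[
\|v_\omega\circ\Xi^{-1}-\sv\|_{H^{j+1}}+\|b_\omega-\sv\|_{H^{j+1}}\lesssim\|u\|_{j',4}\|\nabla v_\omega\|_{H^j}.
\]
Also $\|\nabla\sv\|_{H^j}\lesssim\|W\|_{H^j}\lesssim\delta_1$ by \eqref{divcurl}. Since $\|u\|_{j',4}\lesssim\rho$ is small, \eqref{A1} follows, in fact for $j\leq k_1+20$. By Sobolev's inequality, $v_\omega$ and $\sv$ are also $O(\delta_1)$ in $W^{j-1,\infty}$.

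\subsection{The forcing and the pressure}
In the physical variables let $f=\pa_t\psi+\frac12|\nabla\psi|^2+\mathsf p$. Since $\mathsf p=h$ on the surface and $\pa_th=G(h)\varphi$, the trace of $f$ is the forcing term in the equation for $\varphi$. Euler's equation becomes, in the flat variables,
\[
\pa_tv_\omega+\nabla^hf=\mathbf F:=-\tilde v\cdot\nabla v_\omega-v_\omega\cdot\nabla^hv_{ir}.
\]
We have $\Q_N(\bJ v_\omega)=0$. Differentiating this in time gives
\[
\Q_N(\bM\nabla f)=\Q_N\big(\bJ\mathbf F+(\pa_t\bJ)v_\omega\big).
\]
Now $\|\tilde v\|_{j,\infty}\lesssim\|u\|_{j',4}+\delta_1$, and $\nabla^hv_{ir}$, $\pa_t\bJ$ are of wave type. So \eqref{ell} and \eqref{wavetype} give $\|\nabla f\|_{H^j}+\|\pa_tv_\omega\|_{H^j}\lesssim\se$ for $j\leq k_1+15$. The trace inequality gives the first bound in \eqref{A2}.

The function $\mathsf p-\mathsf p_{ir}$ vanishes on the surface. Its physical Laplacian is $-\nabla^h\cdot\mathbf G$, where $\mathbf G=(2v_{ir}+v_\omega)\cdot\nabla^hv_\omega$. Thus
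\[
\Q_D\big(\bM\nabla(\mathsf p-\mathsf p_{ir})\big)=-\Q_D(\bJ\mathbf G).
\]
Since $v_{ir}$ is regular, $\|\pa_tv_{ir}\|_{j,\infty}\lesssim\|u\|_{j',4}+\se$; if necessary we first run the preceding estimates with a larger $j$, which the choice of $k_2$ allows. Hence $\|\mathbf G\|_{H^j}+\|\pa_t\mathbf G\|_{H^j}\lesssim\se$. Applying \eqref{ell} to the last display and to its time derivative completes the proof of \eqref{A2}. \qed

\section{Dispersive estimates and the drift}

\subsection{Normal form}
Write $\V(u)=-i\Lh u+\V_2(u,u)+\V_3(u)$, where $\V_3$ vanishes to third order and
\[
\V_2(u,u)=-\div_x(h\nabla_x\varphi)-\Lambda(h\Lambda\varphi)+\tfrac i2\Lh\big((\Lambda\varphi)^2-|\nabla_x\varphi|^2\big).
\]
This is a sum of bilinear multipliers acting on $(u_\iota,u_{\iota'})$, $\iota,\iota'\in\{\pm\}$. For input frequencies $\theta,\xi$ the phases are
\begin{equation}\label{phase}
\Phi_{\iota\iota'}=|\theta+\xi|^{1/2}-\iota|\theta|^{1/2}-\iota'|\xi|^{1/2},\qquad|\Phi_{\iota\iota'}|\gtrsim\min(|\theta|,|\xi|,|\theta+\xi|)^{1/2}.
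\end{equation}
Localize the output and the inputs to frequencies $2^l,2^{l_1},2^{l_2}$. The symbols of $\V_2$ then have kernels of $L^1$ norm $O(2^l2^{\min(l_1,l_2)/2})$, and $1/\Phi_{\iota\iota'}$ has a kernel of norm $O(2^{-\min(l,l_1,l_2)/2})$; see \cite[Section 6 and Appendix B]{GP}. Let $\mathcal B$ be the symmetric real-bilinear operator obtained by dividing the symbols by $i\Phi_{\iota\iota'}$. Then, for $1/p=1/p_1+1/p_2$,
\begin{equation}\label{bil}
\|P_l\mathcal B(P_{l_1}g_1,P_{l_2}g_2)\|_{L^p}\lesssim2^{l/2}2^{\max(l_1,l_2)/2}\|P_{l_1}g_1\|_{L^{p_1}}\|P_{l_2}g_2\|_{L^{p_2}}.
\end{equation}
The function $w=u-\mathcal B(u,u)$ solves $(\pa_t+i\Lh)w=G_1+G_2$, with
\[
G_1=\V_3-2\mathcal B(u,\V_2+\V_3),\qquad G_2=i\Lh f-2\mathcal B(u,i\Lh f).
\]
By \eqref{taylor}, $\|\V_3\|_{j,4/3}\lesssim\|u\|_{j',4}^3$. Bernstein's inequality and the bound on the symbols of $\V_2$ then give $\|\V_2+\V_3\|_{\ell^1_jL^2}\lesssim\|u\|^2_{\ell^1_{j'}L^4}$. So there is $k'\geq k+5$, depending only on $k$, for which the first of the following bounds holds; the second follows from \eqref{A2} and \eqref{bil}:
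\begin{equation}\label{G12}
\|G_1\|_{k+4,4/3}\lesssim\|u\|_{\ell^1_{k'}L^4}^3,\qquad\|G_2\|_{H^{k_1+2}}\lesssim\se.
\end{equation}
We take $k_1\geq2k'$. Using \eqref{apB} for the factor of higher frequency in \eqref{bil}, we get for $j\leq s-3$
\begin{equation}\label{Buu}
\|\mathcal B(u,u)\|_{\ell^1_j(L^2\cap L^4)}\lesssim\rho\|u\|_{\ell^1_0L^4},\qquad
\|\mathcal B(u,u)\|_{\ell^1_jL^4_{t,x}(I)}\lesssim\rho\|u\|_{\ell^1_0L^4_{t,x}(I)}.
\end{equation}
In particular $\|w\|_{H^{s-3}}\lesssim\rho$. By Bernstein's inequality we also have
\begin{equation}\label{Buu2}
\|\mathcal B(u,u)\|_{\ell^1_{k+1}L^2_tL^\infty_x(I)}\lesssim\|u\|^2_{\ell^1_{k'}L^4_{t,x}(I)}.
\end{equation}

\subsection{Proof of Proposition \ref{propB}}
Let $S=\|u\|_{\ell^1_{k_1}L^4_{t,x}}$. Since $s\gg k_2$, we have $\|u\|_{k_2,4}\lesssim\|u\|_{L^4}^{0.99}\rho^{0.01}$. By \eqref{par},
\begin{equation}\label{inte}
\int_0^T\se\,dt\lesssim\delta_1^2T+\delta_1T^{0.7525}(S+\rho)\lesssim\delta^{1/25}(S+\rho).
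\end{equation}
For $l\leq0$, Lemma \ref{lemlin} gives $\|P_lw\|_{L^4_{t,x}}\lesssim2^{3l/8}(\rho+S^3+\int\se)$. For $l>0$, divide $[0,T]$ into $n_l=2^{l(2k_1+6)}$ intervals, on each of which $\int\|u\|^4_{\ell^1_{k_1}L^4}dt\leq S^4/n_l$. On each interval $\|G_1\|_{L^{4/3}_{t,x}}\lesssim S^3n_l^{-3/4}$. Apply Lemma \ref{lemlin} on each of them and sum the fourth powers:
\[
\|P_lw\|_{L^4_{t,x}}\lesssim2^ln_l^{1/4}2^{-l(s-3)}\rho+2^{2l}n_l^{-1/2}S^3+2^l\|P_lG_2\|_{L^1_tL^2_x}
\lesssim2^{-l(k_1+1)}\Big(\rho+S^3+\int\se\Big).
\]
With \eqref{Buu} and \eqref{inte} this gives $S\lesssim\rho+S^3+(\rho+\delta^{1/25})S$. By continuity in $T$ we get $S\lesssim\rho$, and then the bound for $\int\se$.

Lemma \ref{lemlin} on $[0,T]$ and \eqref{G12} now give $\|w\|_{\ell^1_{k+1}\Y}\lesssim\rho$. Each $\Y$ is controlled by $L^2_tL^\infty_x\cap L^4_{t,x}$, so \eqref{Buu} and \eqref{Buu2} give the same bound for $u$.

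Let us spell out the bound in $\mathcal S_L$. In a decomposition $g=g'+g''$ we may replace the two terms by $g\mathbf 1_{|g'|\geq|g''|}$ and $g\mathbf 1_{|g'|<|g''|}$, at the cost of a factor $2$. So $P_lu=g_l'+g_l''$, nearly optimally, with $|g_l'|\leq|P_lu|$. Apply a fattened projection $\tilde P_l$ and sum over $l$. This gives, for each $L\geq 1$,
\begin{equation}\label{split}
u=u'+u'',\qquad\|u'\|_{L^2_tW^{k,\infty}}\lesssim\rho L^{1/2},\qquad\|u''\|_{L^4_tW^{k+1,4}}\lesssim\rho2^{-L}.
\end{equation}
By almost orthogonality, $\|m(D)u'(t)\|_{L^2}\lesssim\|m(D)u(t)\|_{L^2}$ for all the weights \eqref{weight} below. Taking $L=\log_2(1/\delta)$ we obtain $\int\|u\|_{r,\infty}^2dt\lesssim\rho^2(L+4^{-L}T^{1/2})\lesssim\rho^2\log(1/\delta)$. The bound for $\int\A^2$ follows from \eqref{par}. \qed

\subsection{Proof of Proposition \ref{propC}}
In \eqref{CL} we have $\pa_tZ=\nabla\Lambda^{-1}e^{z\Lambda}G(h)\varphi$, and the terms containing $v_\omega$ add up to $D\Psi\,v_\omega$. Thus $\sd=Y_{ir}\circ\Xi^{-1}+(b_\omega-\sv)$, where
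\[
Y_{ir}=v_{ir}-\big(D\Theta^{-1}(v_{ir}-\pa_t\Theta)\big)\cdot\nabla Z-\nabla\Lambda^{-1}e^{z\Lambda}G(h)\varphi .
\]
The first two terms are regular maps of $u$. The third is a regular map composed with a multiplier bounded in the norms $\|\cdot\|_{j,2}$. Let $\psi_1=e^{z\Lambda}\varphi$. By \eqref{shape}, up to cubic terms,
\[
v_{ir}=\nabla\psi_1+H\pa_z\nabla\psi_1-\nabla e^{z\Lambda}(h\Lambda\varphi),\qquad
G(h)\varphi=\Lambda\varphi-\div_x(h\nabla_x\varphi)-\Lambda(h\Lambda\varphi).
\]
So the linear part of $Y_{ir}$ vanishes, and its quadratic part is
\[
Y^{[2]}=H\pa_z\nabla\psi_1-\nabla_x\psi_1\cdot\nabla_xZ+\nabla\Lambda^{-1}e^{z\Lambda}\div_x(h\nabla_x\varphi).
\]
By \eqref{taylor}, $\|Y_{ir}-Y^{[2]}\|_{8,2}\lesssim\|u\|_{r,6}^3$. Define
\[
\sigma=e^{-|x|}*\sum_{|\alpha|\leq8}\sup_z|\pa^\alpha Y^{[2]}|+\|u\|_{r,6}^3+\se .
\]
Then $\sigma(t,x+x')\leq e^{|x'|}\sigma(t,x)$. The bound on $\sd$ in \eqref{C1} follows from $W^{2,1}_{loc}(\R^2)\subset L^\infty_{loc}$, from $|\Xi-\mathrm{id}|\leq1$ and from \eqref{A1}. The bound $\sigma\lesssim\A^2$ follows from \eqref{poisson} and $\|u\|_{r,6}^3\lesssim\|u\|_{r,\infty}^2\|u\|_{H^r}$.

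Let $\mathsf K_l=2^{2l}\jp{2^lx}^{-3}$. The kernel of $e^{z\Lambda}\tilde P_l$, composed with a smooth homogeneous multiplier of degree $e$, is $O(2^{le}\mathsf K_l)$ uniformly in $z$. Therefore, for $|\alpha|\leq8$,
\[
\sup_z|\pa^\alpha Y^{[2]}|\lesssim\Gamma^2+\sum_l2^{-|l|}\mathsf K_l*\Gamma^2,\qquad\Gamma:=\sum_l\jp{2^l}^{20}\,\mathsf K_l*|P_lu|.
\]
The norm $\mathcal T$ is translation invariant. So Minkowski's inequality proves \eqref{C2} along any horizontal curve $\mathsf x(t)$ of speed at most $\delta^{1/2}$.

If $X$ is a trajectory of $b$, let $\mathsf x(t)$ be the horizontal part of $X(0)+\int_0^t\sv(t',X(t'))dt'$. Its speed is $O(\delta_1)$. Its distance $d(t)$ from the horizontal part of $X(t)$ satisfies
\[
d(t)\lesssim\int_0^t\sigma(t',X(t'))\,dt'\leq\int_0^te^{d(t')}\sigma(t',\mathsf x(t'))\,dt'\lesssim\rho\sup_{t'\leq t}e^{d(t')}.
\]
By continuity $d\leq1$. Hence $\sigma(t,X(t))\leq e\,\sigma(t,\mathsf x(t))$, and \eqref{C2} holds for $X$. \qed

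\section{Energy estimates}\label{secen}

\subsection{Weights and elliptic bounds}
We use the weights
\begin{equation}\label{weight}
m(\xi)=\jp\xi^{s_2}\jp{\xi/\lambda}^{s_1-s_2},\qquad5\leq s_1\leq s_2\leq N,\qquad\lambda\geq1.
\end{equation}
Let $\|\cdot\|_{m-d}$ be the norm of the Sobolev space $H^{m-d}$ with weight $m\jp\xi^{-d}$, on $\R^2$, or on $\Rm$ by restriction from $\R^3$. It is equivalent to the infimum of $\|g'\|_{H^{s_2-d}}+\lambda^{s_2-s_1}\|g''\|_{H^{s_1-d}}$ over $g=g'+g''$. So linear estimates in Sobolev spaces, such as trace, Poisson and elliptic estimates, hold in these spaces uniformly in $\lambda$. For $d\leq3$ the usual Littlewood--Paley proof gives
\[
\|g_1g_2\|_{m-d}\lesssim\|g_1\|_{L^\infty}\|g_2\|_{m-d}+\|g_2\|_{L^\infty}\|g_1\|_{m-d},
\]
and the corresponding Moser estimate. We treat two cases at once.

\begin{enumerate}
\item[(a)] Our solution, with $m=\jp\xi^N$ and $\N=\|h\|_m+\|v\|_m+\eta^{-1}\|W\|_{H^{N-1}}$.
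\item[(b)] Any smooth irrotational solution with $\|u\|_{H^k}$ small, with any weight \eqref{weight}. Here $\N=\|h\|_m+\|v\|_m$ and $\A=\|u\|_{r,\infty}$, and terms involving $W$ are absent.
\end{enumerate}
In both cases $\A$ is small, while $\N$ need not be. In case (a), when we absorb a term or differentiate a norm at top order, it is understood that we first use $s_1=N-1$, $s_2=N$, keeping $\N$ unchanged, and then let $\lambda\to\infty$.

Let $n$ be a large absolute constant, fixed before $r$. By a {\it coefficient} we mean a component of $\nabla H$ or $\Pi$, a first derivative of one in $(t,x,z)$, or a trace of these. By \eqref{taylor} and Proposition \ref{propA}, a coefficient $c$ has a linear part $c^{[1]}$ with
\begin{equation}\label{coef}
c^{[1]}=\sum_\pm\mu_\pm(D)e^{z\Lambda}u_\pm,\qquad\|c^{[1]}\|_{n,\infty}\lesssim\A,\qquad\|c-c^{[1]}\|_{n,\infty}\lesssim\A^2,
\end{equation}
where $\mu_\pm$ are homogeneous of degree at least $1$. For example, the linear part of $\Pi$ is $\nabla H$. Using also \eqref{apV}, we have
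\begin{equation}\label{coefv}
\|v\|_{n,\infty}\lesssim\A,\qquad\|\nabla(v-\nabla e^{z\Lambda}\varphi)\|_{L^\infty}\lesssim\A^2,\qquad\|(\pa_t+i\Lh)u\|_{n,\infty}\lesssim\A^2 .
\end{equation}

Let $(V,B)=v|_{z=0}$, where $V$ is the horizontal part.

\begin{lemma}
We have $\|u\|_{m-1/2}\lesssim\N$ and
\begin{equation}\label{high}
\|\div v\|_{m-1}+\|\curl v\|_{m-1}+\|\nabla(v-\nabla e^{z\Lambda}\Lambda^{-1}B)\|_{m-1}+\|\Pi-\nabla H\|_{m-1/2}\lesssim\A\N .
\end{equation}
\end{lemma}

\begin{proof}
We have $\|\nabla Z\|_{m-1/2}\lesssim\|h\|_m$. In case (a) the tame composition estimate gives
\[
\|\omega\|_{H^{N-1}}\lesssim\|W\|_{H^{N-1}}+\|W\|_{W^{1,\infty}}\|\nabla Z\|_{H^{N-1}}\lesssim\A\N .
\]
Both $\div v$ and $\curl v-\omega$ are sums of terms $J^{-1}\pa H\,\pa_zv$. This bounds the first two terms in \eqref{high}. The third is bounded by \eqref{divcurl}, since $v-\nabla e^{z\Lambda}\Lambda^{-1}B$ has zero normal trace.

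Next, $\mathsf p-H$ vanishes at $z=0$, and
\[
\Delta(\mathsf p-H)=-J\tr(\nabla^hv)^2-\div((\bM-I)\nabla\mathsf p),\qquad J\tr(\nabla^hv)^2=\div(\bJ\,v\cdot\nabla^hv).
\]
Use the divergence form to estimate $\nabla(\mathsf p-H)$ in $L^2$, and the first form to estimate $\nabla^2(\mathsf p-H)$ in $H^{m-3/2}$. We get $\|\nabla(\mathsf p-H)\|_{m-1/2}\lesssim\A\N+\A\|\nabla\mathsf p\|_{m-1/2}$, and the bound for $\Pi$ follows by absorption. In the same way $\Q_N(\bM\nabla\psi)=\Q_N(\bJ v)$ gives $\|\nabla\psi\|_{m-1/2}\lesssim\N$. The trace inequality then bounds $u$.
\end{proof}

\subsection{Paradifferential calculus with quadratic remainders}
For $\kappa(x,\xi)$ smooth and homogeneous of degree $e$ in $\xi\neq0$, let
\[
T_\kappa g=\sum_{l\geq-5}(P_{\leq l-5}\kappa)(x,D)P_lg,\qquad R(g_1,g_2)=g_1g_2-T_{g_1}g_2-T_{g_2}g_1 .
\]
Let $[\kappa]$ be the supremum, over $x$ and $|\xi|=1$, of the first ten $\xi$-derivatives of $\kappa$. We use the following standard facts \cite[Chapters 5 and 6]{Met}.
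\begin{enumerate}
\item[(T1)] $T_\kappa$ has order $e$ and norm $O([\kappa])$.
\item[(T2)] $T_\kappa T_{\kappa'}-T_{\kappa\kappa'}$ has order $e+e'-1$ and norm $O\big(([\kappa]+[\nabla_x\kappa])([\kappa']+[\nabla_x\kappa'])\big)$.
\item[(T3)] $T_\kappa^*-T_{\bar\kappa}$, and the commutator of $T_\kappa$ with a smooth multiplier of symbol type, gain one derivative and have norm $O([\nabla_x\kappa])$.
\end{enumerate}
Only $\nabla_x\kappa$ appears in (T3) because, for $\kappa=c(x)\nu(\xi)$, each dyadic piece is a commutator of $P_{\leq l-5}c$ with a multiplier at frequency $2^l$; a general $\kappa$ is expanded in Fourier series in $\xi/|\xi|$. This argument applies to the multipliers $m$ and $m^2$, uniformly in $\lambda$.

From now on a {\it symbol} is a smooth function of the coefficients and of $\xi\neq0$, homogeneous in $\xi$. By \eqref{coef} it has an expansion $\kappa^{[0]}(\xi)+\kappa^{[1]}+O(\A^2)$, which can be differentiated in $x$. Let $\mathcal Q^d$ be the class of bilinear multipliers $q(\theta,\xi)$ supported in $\{|\xi|\geq1,\ |\theta+\xi|\geq1,\ |\theta|\leq C|\xi|\}$ and satisfying
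\begin{equation}\label{Qd}
|\pa_\theta^\alpha\pa_\xi^{\alpha'}q|\lesssim|\theta|^{1-|\alpha|}\jp\theta^{C_{\alpha\alpha'}}|\xi|^{d-|\alpha'|},
\end{equation}
with absolute exponents $C_{\alpha\alpha'}$. On the support, $|\xi|/\jp\theta\lesssim|\theta+\xi|\lesssim|\xi|$. So the class is preserved by multiplication by $m(\theta+\xi)/m(\xi)$, and multiplication by a standard symbol in $\theta+\xi$ just shifts $d$. Decomposing dyadically in $\theta$, we see that $Q(g,\cdot)$ is a pseudodifferential operator of class $S^d_{1,0}$. For $n$ large, any fixed number of its seminorms are $O(\|g\|_{n,\infty})$. This remains true if $|\theta|^{1-|\alpha|}$ is replaced by $|\theta|^{1/2-|\alpha|}$ in \eqref{Qd}.

\begin{defi}
Let $\|\cdot\|_{[d]}$ be the norm of $H^{m-d}(\R^2)$, or of $L^2_zH^{m-d+1/2}_x$ for functions on $\Rm$. Below, $j_0$ is some absolute integer, the multipliers do not depend on the solution, and $z=0$ for functions on $\R^2$. A function $g$ is {\it linear of order $d$} if $\|g\|_{[d]}\lesssim\N$ and
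\[
\Big\|P_{>j_0}\Big(g-\sum_\pm\nu_\pm(D)e^{z\Lambda}U_\pm\Big)\Big\|_{[d]}\lesssim\A\N
\]
for multipliers $\nu_\pm$ of order $d$. It is {\it admissible of order $d$}, written $g\equiv_d0$, if
\[
\Big\|P_{>j_0}g-\sum_{\iota,\iota'}Q_{\iota\iota'}(e^{z\Lambda}u_\iota,e^{z\Lambda}U_{\iota'})\Big\|_{[d]}\lesssim\A^2\N,\qquad Q_{\iota\iota'}\in\mathcal Q^d .
\]
\end{defi}

Here $U_+=U$ and $U_-=\bar U$, with $U$ the following good unknown. Let $\zeta=\nabla_xH$, let $a=-\pa_yp|_{\pa\D_t}$ be the Taylor coefficient, so that $\Pi|_{z=0}=(a\zeta,1-a)$, and set
\[
\ell=\big((1+|\zeta|^2)|\xi|^2-(\zeta\cdot\xi)^2\big)^{1/2},\qquad\gamma=(a\ell)^{1/2},\qquad\vartheta=B-T_\zeta\cdot V,\qquad U=h+iT_{1/\gamma}\vartheta .
\]
By (T1), $\|U\|_m\lesssim\N$ and $\|P_{>0}(U-h-i\Lambda^{-1/2}B)\|_m\lesssim\A\N$. By \eqref{high}, the following are therefore linear: $h$, of order $0$; $V,B,\vartheta$, of order $1/2$; $\Pi$, smooth functions of $\nabla H$ vanishing at $0$, and their traces, of order $1$; and $\nabla v$, of order $3/2$. Since $\|B\|_{H^{-1/2}}\lesssim\|v\|_{L^2}+\|\div v\|_{L^2}$, we also obtain, for each fixed $j\geq0$,
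\begin{equation}\label{equiv}
\N^2\approx\|P_{>j}U\|_m^2+\mathcal H+\eta^{-2}\|W\|_{H^{N-1}}^2 .
\end{equation}

\begin{lemma}\label{lemrules}
Let $\kappa,\kappa'$ be symbols of degrees $e,e'$, and let $g$ be linear of order $d\leq3/2$.
\begin{enumerate}
\item[(i)] $(T_\kappa T_{\kappa'}-T_{\kappa\kappa'})g\equiv_{d+e+e'-1}0$ and $[T_V\cdot\nabla_x,T_\kappa]g\equiv_{d+e}0$.
\item[(ii)] If $\kappa^{[0]}=0$, then $T_\kappa g\equiv_{d+e}0$.
\item[(iii)] If $c$ is a coefficient, then $R(c,g)\equiv_{d-1}0$. If $c$ is a component of $\nabla v$, then $T_cg\equiv_d0$ and $R(c,g)\equiv_d0$.
\item[(iv)] If $F\equiv_{d}0$, then $T_\kappa F\equiv_{d+e}0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), split each symbol into $\kappa^{[0]}$ and $\tilde\kappa=\kappa-\kappa^{[0]}$. The terms with $\kappa'^{[0]}$ vanish at high frequency. The term with $\tilde\kappa,\tilde\kappa'$ is $O(\A^2\N)$ by (T2). At high frequency what remains is $[T_{\kappa^{[0]}},T_{\tilde\kappa'}]g$. By (T3) we may replace $\tilde\kappa'$ and $g$ by their linear parts, with an error $O(\A^2\N)$. The resulting bilinear symbols are paraproduct cutoffs times
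\[
\big(\kappa^{[0]}(\theta+\xi)-\kappa^{[0]}(\xi)\big)\mu(\theta)\nu(\xi),
\]
with $\mu$ homogeneous of positive degree and $\nu$ of order $d+e'$. After a cutoff to high frequencies they belong to $\mathcal Q^{d+e+e'-1}$. The commutator with $T_V\cdot\nabla_x$ is treated in the same way; by (T2) and (T3) it only requires \eqref{coefv}.

In (ii) and (iii) we replace both factors by their linear parts. The errors are bounded using (T1) and the standard estimates $\|R(c,g)\|_{[d-j]}\lesssim\|c\|_{j,\infty}\|g\|_{[d]}$, $j=0,1$. The linear parts of the coefficients and of $\nabla v$ have degree at least one, as \eqref{Qd} requires. In (iv), $\|P_{>j_0}F\|_{[d]}\lesssim\A\N$, so $\kappa$ may be replaced by $\kappa^{[0]}$.
\end{proof}

\subsection{The equation for the good unknown}
Let $\mathcal D=\pa_t+T_V\cdot\nabla_x$.

\begin{lemma}\label{lemU}
We have $\mathcal DU+iT_\gamma U\equiv_00$.
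\end{lemma}

\begin{proof}
We use Lemma \ref{lemrules} throughout.

{\it Step 1: The pressure}. Write $\Pi=(\Pi',\Pi_3)$. Its physical curl is zero and its physical divergence is $-\tr(\nabla^hv)^2$. In the flat variables this gives
\[
\mathbf S\,\pa_z\Pi=J\mathbf C(D)\Pi-J\tr(\nabla^hv)^2e_3,\qquad
\mathbf S=\begin{pmatrix}I&\zeta\\-\zeta^T&1\end{pmatrix},\quad
\mathbf C=\begin{pmatrix}0&i\xi\\-i\xi^T&0\end{pmatrix}.
\]
Let $\mathbf A=J\mathbf S^{-1}\mathbf C$, which is linear in $\xi$. The difference $\mathbf A(x,z,D)\Pi-T_{\mathbf A}\Pi$ consists, at high frequency, of terms $T_cg+R(c,g)$ with $c$ a component of $\nabla_x\Pi$ and $g$ linear of order $1$. The source term is a constant coefficient quadratic form in $\nabla v$, plus $O(\A^2\N)$ in $H^{m-1}$. Hence
\[
\pa_z\Pi\equiv_{3/2}T_{\mathbf A}\Pi .
\]
Consider the row vector $\mathbf e=(i\xi,\ell)$, and let $\nu=(i\zeta\cdot\xi-\ell)/(1+|\zeta|^2)$. One checks that
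\[
(i\xi-\nu\zeta,\,-\nu)\,\mathbf S=\mathbf e,\qquad(i\xi-\nu\zeta,\,-\nu)\,\mathbf C=\nu\mathbf e,
\]
so that $\mathbf e\mathbf A=J\nu\mathbf e$. Thus $\phi=T_{\mathbf e}\Pi$ satisfies $\pa_z\phi\equiv_{5/2}T_{J\nu}\phi$. In other words
\[
(\pa_z+\Lambda)P_{>j_0}\phi=P_{>j_0}T_{J\nu+|\xi|}\phi+\sum Q_{\iota\iota'}(e^{z\Lambda}u_\iota,e^{z\Lambda}U_{\iota'})+O_{L^2_zH^{m-2}}(\A^2\N),
\]
with $Q_{\iota\iota'}\in\mathcal Q^{5/2}$. At frequencies $\geq1$, the inverse of $\pa_z+\Lambda$ maps $L^2_zH^{m-2}$ into $L^2_zH^{m-1}$, with trace in $H^{m-3/2}$. Since $[J\nu+|\xi|]\lesssim\A$, absorption gives $\|P_{>j_0}\phi\|_{L^2_zH^{m-1}}\lesssim\A\N$. After increasing $j_0$, the first term on the right is therefore $O(\A^2\N)$ too. Now multiply by $e^{z\Lambda}$ and integrate in $z$. This divides the bilinear symbols by $|\theta|+|\xi|+|\theta+\xi|$, which maps $\mathcal Q^{5/2}$ to $\mathcal Q^{3/2}$. So $\phi|_{z=0}\equiv_{3/2}0$, that is,
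\[
\div_x(a\zeta)-T_\ell(a-1)\equiv_{3/2}0 .
\]
We have $a\zeta\equiv_0T_a\nabla h+T_\zeta(a-1)$, and hence $T_{\ell-i\zeta\cdot\xi}(a-1)\equiv_{3/2}-T_{a|\xi|^2}h$. Applying the operator with symbol $(\ell+i\zeta\cdot\xi)/|\xi|^2$ gives
\begin{equation}\label{taylorcoef}
T_{1+|\zeta|^2}(a-1)\equiv_{1/2}-T_{a(\ell+i\zeta\cdot\xi)}h .
\end{equation}

{\it Step 2: The boundary equations}. Restricting \eqref{euler} to the surface gives
\[
\pa_th=B-V\cdot\zeta,\qquad(\pa_t+V\cdot\nabla_x)(V,B)=(-a\zeta,a-1).
\]
Therefore $\mathcal Dh=\vartheta-R(\zeta,V)\equiv_0\vartheta$ and $\mathcal D(V,B)\equiv_{1/2}(-a\zeta,a-1)$. Moreover $[\mathcal D,T_\kappa]=T_{\pa_t\kappa}+[T_V\cdot\nabla_x,T_\kappa]$, for $\kappa=\zeta$ or $1/\gamma$, is covered by (i) and (ii). Using \eqref{taylorcoef} we find
\[
\mathcal D\vartheta\equiv_{1/2}a-1+T_\zeta\cdot(a\zeta)\equiv_{1/2}T_{1+|\zeta|^2}(a-1)+T_{ia\zeta\cdot\xi}h\equiv_{1/2}-T_{a\ell}h .
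\]
Hence $\mathcal DU\equiv_0\vartheta-iT_\gamma h\equiv_0-iT_\gamma U$.
\end{proof}

\subsection{The modified energy}
Let $\sU=m(D)U$. With $j_0$ from Lemma \ref{lemU}, let $\chi=P_{>j_1}$, where $j_1\gg j_0$ is absolute.

\begin{lemma}\label{lemE}
There are bilinear multipliers $\mathfrak B_{\iota\iota'}$, depending only on $m$, such that
\[
\E=\|\chi\sU\|_{L^2}^2-\Re\sum_{\iota,\iota'}\jp{\mathfrak B_{\iota\iota'}(u_\iota,\sU_{\iota'}),\sU}
\]
satisfies
\[
\E+\mathcal H+\eta^{-2}\|W\|_{H^{N-1}}^2\approx\N^2,\qquad\Big|\frac{d\E}{dt}\Big|\lesssim\A^2\N^2 .
\]
Uniformly in $\lambda$, they satisfy the conditions defining $\mathcal Q^0$, with $|\theta|^{1/2-|\alpha|}$ in place of $|\theta|^{1-|\alpha|}$.
\end{lemma}

\begin{proof}
Let $\sL=T_{V\cdot\xi+\gamma-|\xi|^{1/2}}$, so that $(\pa_t+i\Lh+i\sL)U\equiv_00$. The contribution of $\sL$ to $\frac d{dt}\|\chi\sU\|^2_{L^2}$ is
\[
\big\langle-i\big([\chi^2m^2,\sL]+(\sL-\sL^*)\chi^2m^2\big)U,U\big\rangle .
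\]
The symbol of $\sL$ is real. By (T3), \eqref{coef} and \eqref{coefv} we may replace it here by its linear part, with an error $O(\A^2\N^2)$. As in Lemma \ref{lemrules}(i), this produces multipliers in $\mathcal Q^0$ acting on $(u_\iota,\sU)$. Together with Lemma \ref{lemU} we get
\[
\frac d{dt}\|\chi\sU\|_{L^2}^2=\Re\sum_{\iota,\iota'}\jp{Q'_{\iota\iota'}(u_\iota,\sU_{\iota'}),\sU}+O(\A^2\N^2),
\]
where $Q'_{\iota\iota'}\in\mathcal Q^0$ is supported in $|\xi|,|\theta+\xi|\geq2^{j_0+5}$.

Let $\mathfrak B_{\iota\iota'}$ have symbol $q'_{\iota\iota'}/(i\Phi_{\iota\iota'})$. If $|\theta|\leq|\xi|/100$, then $|\Phi_{\iota+}|\approx|\theta|^{1/2}$ and $|\Phi_{\iota-}|\approx|\xi|^{1/2}$, with the corresponding bounds on derivatives. Otherwise all three frequencies lie between a constant and $C\jp\theta$, and $|\Phi_{\iota\iota'}|\gtrsim1$ by \eqref{phase}. This proves the last claim, and shows that $\mathfrak B_{\iota-}$ even has order $-1/2$. The correction is $O(\A\N^2)$, so the equivalence follows from \eqref{equiv}.

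Now differentiate the correction. The linear parts of the equations cancel the terms with $Q'$. The nonlinear part of $\pa_tu$ contributes $O(\A^2\N^2)$ by \eqref{coefv}. At the frequencies involved,
\[
(\pa_t+i\Lh)\sU=-T_V\cdot\nabla_x\sU-iT_{\gamma-|\xi|^{1/2}}\sU+O_{L^2}(\A\N),
\]
and the last term also contributes $O(\A^2\N^2)$. It remains to treat the first two terms on the right.

The operators $\mathfrak b=\mathfrak B_{\iota\iota'}(u_\iota,\cdot)$, $T_V\cdot\nabla_x$ and $T_{\gamma-|\xi|^{1/2}}$ are pseudodifferential of type $(1,0)$. By \eqref{coef} and \eqref{coefv}, the finitely many seminorms needed for the standard $L^2$ calculus are $O(\A)$. For $\iota'=+$ the contribution is $\jp{i(\sL^*\mathfrak b-\mathfrak b\sL)\sU,\sU}$, and this operator has order $0$ and norm $O(\A^2)$. For $\iota'=-$, the operator $T_V\cdot\nabla_x$ is real, so it acts on $\bar\sU$ as it does on $\sU$, and again appears in a commutator. Finally $T_{\gamma-|\xi|^{1/2}}$ has order $1/2$ and $\mathfrak b$ has order $-1/2$, so these terms are $O(\A^2\N^2)$ separately.
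\end{proof}

\subsection{Proof of Proposition \ref{propD}}
Let $Y=v-\mathbf D_tZ=b\circ\Xi$. Its third component is $\mathbf D_tz=\tilde v_3$, which vanishes at $z=0$. Since $\div Z=0$ and $\curl Z=0$, the divergence and curl of $\mathbf D_tZ$ are bilinear in $\nabla\tilde v$ and $\nabla Z$. By \eqref{divcurl} and \eqref{high},
\[
\|\nabla Y\|_{H^{N-1}}\lesssim\A\N+\A\|\nabla\tilde v\|_{H^{N-1}}\lesssim\A\N+\A\|\nabla Y\|_{H^{N-1}} .
\]
After absorption and composition with $\Xi^{-1}$ we get $\|\nabla b\|_{H^{N-1}}\lesssim\A\N$. By \eqref{apV} and \eqref{C1}, $\|\nabla b\|_{L^\infty}\lesssim\A^2$ and $\|W\|_{L^\infty}\lesssim\eta^2$. The standard energy estimate for \eqref{CL} gives
\begin{equation}\label{transp}
\frac d{dt}\|W\|_{H^{N-1}}\lesssim\|\nabla b\|_{L^\infty}\|W\|_{H^{N-1}}+\|W\|_{L^\infty}\|\nabla b\|_{H^{N-1}}.
\end{equation}
The right side is $O(\eta\A^2\N)$, because $\eta\leq\A$. With Lemma \ref{lemE} and Gronwall's inequality we obtain $\N(t)\lesssim\N(0)\exp(C\int\A^2)$. We have $\N(0)\lesssim\e\eta^{-1}$. By Proposition \ref{propB} the exponential is at most $\delta^{-1/2}$ if $c_0$ and $\rho$ are small. \qed

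\section{Proof of Proposition \ref{propE}}\label{secunif}

Fix $\lambda=2^l$ with $1\leq\lambda\leq\lambda_*:=\delta^{-1/(100s)}$. Take $s_1=5$ and $s_2=s+1$ in \eqref{weight}, so that $\lambda^{-s}m$ is a symbol of order $5$ uniformly in $\lambda$. Every $g$ which is small in $H^k$ is the boundary variable of an irrotational state. Let $\E(g)$, $\N(g)$, $U(g)$ be the quantities of Section \ref{secen}, case (b), for this state, and let
\[
F(g)=d\E(g)[\V(g)] .
\]

\begin{lemma}
If $\|g\|_{H^k}$ is small, then
\begin{gather}
|F(g)|\lesssim\|g\|_{r,\infty}^2\N(g)^2,\label{F1}\\
|dF(g)[g_1]|\lesssim\lambda^{2s}\|g\|_{k,4}^3\|g_1\|_{k,4},\qquad|d\E(g)[g_1]|\lesssim\lambda^{2s}\|g\|_{H^k}\|g_1\|_{H^k},\label{F2}\\
\N(g)+\lambda^s\|g\|_{k,\infty}\approx\|g\|_m+\lambda^s\|g\|_{k,\infty}.\label{F3}
\end{gather}
\end{lemma}

\begin{proof}
For smooth $g$, \eqref{F1} is Lemma \ref{lemE} at $t=0$ for the irrotational solution with datum $g$. The general case follows by density.

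By Lemma \ref{lemreg}, the maps $\lambda^{-s}\sU$ and $\lambda^{-s}\mathfrak B_{\iota\iota'}(g_\iota,\sU_{\iota'})$, and their derivatives along $\V$, are regular and vanish at $0$. The bounds are uniform in $\lambda$, and the number of derivatives lost does not depend on $s$. So $\lambda^{-2s}\E$ and $\lambda^{-2s}F$ are finite sums of terms $\Re\jp{\F_1(g),\F_2(g)}$, with $\F_1,\F_2$ regular and vanishing at $0$. This gives the bound for $d\E$. It also gives
\[
|d^4F(g)[g_1,\dots,g_4]|\lesssim\lambda^{2s}\prod_i\|g_i\|_{k,4}.
\]
Indeed, if one, two or three derivatives fall on $\F_1$, we pair $L^4$ with $L^{4/3}$, or $L^2$ with $L^2$. If all four fall on one factor, we pair $L^2$ with $L^2$ and put two of the $g_i$ in $L^\infty$. By \eqref{F1} and density, the derivatives of $F$ of order at most three vanish at $0$. Taylor's formula gives \eqref{F2}.

Finally, $P_{>0}(U(g)-g)$ is regular and vanishes to second order. So its $H^m$ norm is $O(\lambda^s\|g\|_{k,\infty}\|g\|_{H^k})$. Since $\N(g)\approx\|P_{>0}U(g)\|_m+\|g\|_{L^2}$ by \eqref{equiv}, we get \eqref{F3}.
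\end{proof}

We evaluate these functionals on the boundary variable $u(t)$ of our solution. Conservation of energy gives $\|u\|_{L^2}\lesssim\e$. So $E:=\E(u)+C\e^2$ is comparable to $\N(u)^2+\e^2$ for a suitable $C$, and $E(0)\lesssim\e^2$. By Proposition \ref{propA} and \eqref{F2},
\[
\frac{dE}{dt}=F(u)+O(\lambda^{2s}\rho\,\se).
\]
Use \eqref{split} with $2^L=2\lambda^{2s}$, and let $A_1=\|u'\|_{k,\infty}$ and $A_2=\|u''\|_{k+1,4}$. Note that $\|u\|_{k,\infty}\lesssim A_1+A_2$.

If $A_1+A_2>\e\lambda^{-s}$, then either $A_2\leq A_1$ or $2A_2>\e\lambda^{-s}$. So \eqref{F1} gives
\[
|F(u)|\lesssim(A_1^2+\e^{-2}\lambda^{2s}A_2^4)E .
\]
If $A_1+A_2\leq\e\lambda^{-s}$, then by \eqref{F3}
\[
\N(u')\lesssim\|u'\|_m+\e\lesssim\|u\|_m+\e\lesssim E^{1/2}.
\]
Also $u'$ is small in $H^k$. We apply \eqref{F1} to $u'$, and \eqref{F2} on the segment from $u'$ to $u$:
\[
|F(u)|\lesssim A_1^2E+\lambda^{2s}A_2(\|u\|_{k,4}+A_2)^3 .
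\]
By \eqref{split} and Proposition \ref{propB},
\begin{gather*}
\int_0^T(A_1^2+\e^{-2}\lambda^{2s}A_2^4)\,dt\lesssim K^4\e^2\log(2\lambda),\\
\int_0^T\lambda^{2s}\big(A_2(\|u\|_{k,4}+A_2)^3+\rho\,\se\big)dt\lesssim\rho^4+\rho^2\delta^{1/50}\leq\e^2 .
\end{gather*}
For $\e$ small in terms of $K$, Gronwall's inequality gives $E\lesssim\e^2\lambda^{1/2}$. Since $\lambda^{s+1/2}\|P_lu\|_{L^2}\lesssim\|u\|_{m-1/2}\lesssim\N(u)$, we conclude that
\[
2^{ls}\|P_lu\|_{L^2}\lesssim\e2^{-l/4},\qquad1\leq2^l\leq\lambda_* .
\]
Frequencies below $1$ are controlled by $\|u\|_{L^2}$. By Proposition \ref{propD}, frequencies above $\lambda_*$ contribute at most $C\lambda_*^{-(N-1-s)}\e\delta^{-2}\lesssim\e$ to $\|u\|_{H^s}$, because $N\geq202s$. \qed

\section{The vorticity equation: proof of the main theorems}\label{secvort}

\subsection{Proof of Theorem \ref{thmB}}
If $\omega_0=0$, Theorem \ref{thmC} applies with $\eta=\delta$ and $T=\delta^{-5/4}$ for all small $\delta$, so the solution is global. Otherwise let $\mu_0=\|\omega_0\|_{L^\infty}$, $\mu_1=\|\omega_0\|_{L^2\cap C^\beta}$, and for a large constant $C_1$ set
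\[
\delta=C_1\|\omega_0\|_{L^2},\qquad\e=\max(\e_0,\delta^{1/2}),\qquad\eta^2=\max(C_1\mu,\delta^{5/4}),\qquad T=\eta^{-2}.
\]
By interpolation $\mu\lesssim\mu_1\lesssim\|\omega_0\|_{H^3}\lesssim\delta^{0.9}$, so \eqref{par} holds. By \eqref{logineq}, \eqref{apV} holds strictly at $t=0$. In view of Theorem \ref{thmC} it suffices to improve \eqref{apV} on any subinterval $[0,T']$ where it holds. The constants below do not depend on $C_1$.

By \eqref{C1} and \eqref{C2}, $\int|\nabla b(t,X(t))|dt\leq1+C\e$ along every trajectory. So the flow of $b$ is uniformly bi-Lipschitz. Since $\frac d{dt}W(t,X)=(W\cdot\nabla b-W\div b)(t,X)$, we get
\[
\|W\|_{L^2}\lesssim\|\omega_0\|_{L^2},\qquad\|W\|_{L^\infty}\lesssim\mu_0 .
\]
Let $X,\tilde X$ be two trajectories at distance $d\leq1$ at some time. Their distance is comparable to $d$ at all times. By \eqref{divcurl} and \eqref{C1},
\[
|\nabla b(t,X)-\nabla b(t,\tilde X)|\lesssim\big(\|W\|_{L^2\cap C^\beta}+\sigma(t,X)\big)d^\beta .
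\]
Subtracting the equations for $W(t,X)$ and $W(t,\tilde X)$, and using \eqref{C2}, we obtain
\[
\|W(t)\|_{L^2\cap C^\beta}\lesssim\mu_1+\mu_0\int_0^t\|W\|_{L^2\cap C^\beta}\,dt' .
\]
As $\mu_0T\leq1$, this norm is $O(\mu_1)$. The right side of \eqref{logineq} is increasing in both norms, so $\|\nabla\sv\|_{L^\infty}\lesssim\mu$. This improves \eqref{apV} for $C_1$ large. The norms of $W$ and $\omega$ that appear here are comparable, so the theorem follows. \qed

\subsection{The waves at large times}
We turn to Theorem \ref{thmA}, and take $\e=\bar\e$. Objects attached to the irrotational solution carry the superscript $\flat$. We have just seen that this solution is global. Its forcing and its mean velocity vanish, so Propositions \ref{propB} and \ref{propC} hold for it on $[0,\infty)$, apart from the bound on $\int\A^2$, with $\se$ replaced by $0$ and with $\mathcal T$ defined by constant curves. By \eqref{G12} and the dual Strichartz estimate, $e^{it\Lh}w^\flat(t)$ converges in $H^{k+2}$ to some $w_\infty$.

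Consider a family of solutions with data $(h_0,v_0^\flat+\e_1v_*)$ which satisfy \eqref{par} and \eqref{apV} on intervals $[0,T]$, where $T$ depends on $\e_1$ and $\delta\to0$ as $\e_1\to0$. Let $I=[T_1,T]$. We write $o(1)$ for a quantity whose $\limsup$ as $\e_1\to0$ tends to zero as $T_1\to\infty$.

\begin{lemma}\label{lemtail}
Uniformly over trajectories of $b$ and constant curves $X$,
\[
\int_I\sigma(t,X(t))\,dt=o(1),\qquad\sup_{t\in I}\Big(\|u-e^{-it\Lh}w_\infty\|_{H^k}+\|Z\|_{7,\infty}\Big)=o(1).
\]
The same holds for the irrotational solution with $T=\infty$.
\end{lemma}

\begin{proof}
By continuous dependence on $[0,T_1]$, we have $\|w(T_1)-e^{-iT_1\Lh}w_\infty\|_{H^{k+2}}=o(1)$. The free wave $e^{-it\Lh}w_\infty$ is $o(1)$ in $\ell^1_k\Y(I)$ for $\Y=L^4_{t,x}$, $L^3_tL^6_x$, $\mathcal T$ and $L^\infty_tL^4_x$. Indeed, this follows from the dispersive estimate when $\hat w_\infty\in C_c^\infty(\R^2\setminus0)$, and in general from density, Lemma \ref{lemlin} and Bernstein's inequality.

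Let $S_j=\|u\|_{\ell^1_jL^4_{t,x}(I)}$. By H\"older's inequality $S_{k'}^3\leq S_0S_{k_1}^2\lesssim\rho^2S_0$. So Lemma \ref{lemlin} on $I$, together with \eqref{G12}, \eqref{Buu} and \eqref{inte}, gives
\[
S_0\lesssim o(1)+\rho S_0+\rho^2S_0 .
\]
Hence $S_0$ and $S_{k'}$ are $o(1)$. Applying Lemma \ref{lemlin} again, with \eqref{Buu} and \eqref{Buu2}, we find that $u$ is $o(1)$ in $\ell^1_k\mathcal T(I)$ and in $\ell^1_kL^3_tL^6_x(I)$. The first claim follows from \eqref{C2}.

We also get $\|w-e^{-it\Lh}w_\infty\|_{H^k}=o(1)$ on $I$. By \eqref{Buu}, $\|u\|_{\ell^1_0L^4}\lesssim\|w\|_{\ell^1_0L^4}=o(1)$, and so $\|u-w\|_{H^k}=o(1)$. The bound on $Z$ follows from Bernstein's inequality and interpolation.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
{\it Step 1: The total drift}. Let $X^\flat_t$ be the flow of $b^\flat=\sd^\flat$. By \eqref{C1}, \eqref{C2} and induction on the order, its derivatives of orders $1$ to $6$ are bounded, and
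\[
|\pa_t\pa^\alpha X^\flat_t|\lesssim\sigma^\flat(t,X^\flat_t),\qquad|\alpha|\leq6 .
\]
By Lemma \ref{lemtail}, $X^\flat_t$ converges in $C^6$ to a diffeomorphism $X_\infty^\flat$ of $\Rm$. The physical flow is $(\Psi^\flat_t)^{-1}\circ X^\flat_t\circ\Psi_0$, and $(\Psi_t^\flat)^{-1}\to\mathrm{id}$ in $C^7$. So it converges to $\mathcal X=X_\infty^\flat\circ\Psi_0$, which preserves volume. The initial velocity $\sv^E(0)=\mathbb P\big((D\mathcal X^{-T}v_*)\circ\mathcal X^{-1}\big)$ belongs to $H^5$.

Let $W_*(t)$ be the push-forward of the two-form $\omega_*$ by $X_t^\flat\circ\Psi_0$. It solves $\pa_tW_*+\mathcal L_{b^\flat}W_*=0$, is bounded in $H^3$, and converges to $W^E(0)$ in $H^2$.

\smallskip
{\it Step 2: The bootstrap}. Fix $\tau<T_*$ and let
\[
M=1+\sup_{t\geq0}\|W_*\|_{H^3}+\sup_{[0,\tau]}\|W^E\|_{H^3}.
\]
Take $\delta=2M\e_1$ and $\eta^2=CM\e_1$. Then $\|W\|_{H^2}\leq2M\e_1$ implies \eqref{apV}. For small $\e_1$, \eqref{par} holds up to time $\tau/\e_1$, since $CM\tau\leq c_0\log(1/\delta)$. So by Theorem \ref{thmC} the solution exists on a maximal interval $[0,T]\subset[0,\tau/\e_1]$ on which $\|W\|_{H^2}\leq2M\e_1$. If $T<\tau/\e_1$, then equality holds at time $T$.

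Fix $T_1$. On $[0,\min(T,T_1)]$ we have $b\to b^\flat$ in $L^\infty_tW^{3,\infty}$ as $\e_1\to0$, by continuous dependence. The equation \eqref{CL} is linear in $W$, so $\e_1^{-1}W-W_*\to0$ uniformly in $H^2$ there. In particular $T>T_1$ for small $\e_1$, and
\[
\Omega(t):=\e_1^{-1}W(t)-W^E(\e_1t)\qquad\text{satisfies}\qquad\|\Omega(T_1)\|_{H^2}=o(1).
\]

\smallskip
{\it Step 3: Comparison with the rigid lid flow}. Let $\sv_\Omega=\e_1^{-1}\sv-\sv^E(\e_1t)$. By \eqref{divcurl}, $\|\sv_\Omega\|_{L^\infty}+\|\nabla\sv_\Omega\|_{H^2}\lesssim\|\Omega\|_{H^2}$. We have
\[
\pa_t\Omega+\mathcal L_b\Omega=-\e_1\mathcal L_{\sv_\Omega}W^E-\mathcal L_{\sd}W^E .
\]
Let $q$ solve $(\pa_t+b\cdot\nabla)q=\sigma$ with $q(T_1)=0$. Then $0\leq q\lesssim\e$ by \eqref{C2}. For a large absolute constant $C_2$ define
\[
E_\Omega=\sum_{|\alpha|\leq2}\int_{\Rm}e^{-C_2q}|\pa^\alpha\Omega|^2\approx\|\Omega\|_{H^2}^2 .
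\]
We differentiate this along the flow of $b=\sv+\sd$. The terms containing derivatives of $\sv$, or $\sv_\Omega$, are $O(M\e_1E_\Omega)$, since $H^2$ is an algebra. By \eqref{C1}, the terms containing $\sd$ have integrands bounded by
\[
Ce^{-C_2q}\sigma\Big(\sum_{|\alpha|\leq2}|\pa^\alpha\Omega|^2+\mathcal M^2\Big),\qquad\mathcal M(x,z):=\sup_{0\leq t'\leq\tau}\sum_{|\alpha|\leq3}|\pa^\alpha W^E(t',x,z)|.
\]
The first part is absorbed by the derivative of the weight. Thus
\[
\frac{dE_\Omega}{dt}\leq CM\e_1E_\Omega+C\int_{\Rm}\sigma\mathcal M^2 .
\]
We have $\mathcal M\in L^2$, because $W^E\in C^1([0,\tau];H^3)$. By Lemma \ref{lemtail} for constant curves, the last term has time integral $o(1)$ over $[T_1,T]$. Therefore
\[
\sup_{[T_1,T]}\|\Omega\|_{H^2}^2\lesssim e^{CM\tau}o(1)=o(1).
\]
Taking $T_1$ large and then $\e_1$ small gives $\|W(T)\|_{H^2}\leq M\e_1$. So $T=\tau/\e_1$, which proves \eqref{intro1}.

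\smallskip
{\it Step 4: Conclusion}. The first limit in \eqref{conv} follows from continuous dependence on $[0,T_1]$ and from Lemma \ref{lemtail}, applied to $u$ and to $u^\flat$. On $[T_1,T]$ the maps $\Theta$ and $\Xi$ are within $o(1)$ of the identity in $C^7$, and $W^E$ is bounded in $H^3$. So the bound on $\Omega$ gives the second limit.

If $T_*<\infty$, then $\int_0^{T_*}\|W^E\|_{L^\infty}=\infty$. This is the criterion of \cite{BKM}, which in $\Rm$ follows from \eqref{logineq} and the $H^4$ version of \eqref{transp}. By \eqref{conv}, the lower limit of $\int_0^{\tau/\e_1}\|\omega\|_{L^\infty}dt$ is at least $\int_0^\tau\|W^E\|_{L^\infty}$ for every $\tau<T_*$. This gives the last claim. \qed

\begin{proof}[Proof of Corollary \ref{coraxi}]
The map $\mathcal X$ commutes with the rotations and reflections that fix the vertical axis, so $\sv^E$ is axisymmetric without swirl. The scalar $W^E_\theta/|x|$ is transported by the flow. It belongs to $L^2\cap L^\infty$, being bounded by $|\nabla W^E|$. For such fields on $\R^3$ the radial velocity satisfies $\|\sv_{rad}/|x|\|_{L^\infty}\lesssim\|W_\theta/|x|\|_{L^2\cap L^\infty}$, see \cite{Da}. This applies to the reflection of $\sv^E$ across $z=0$. The stretching rate of $W^E_\theta$ is $\sv^E_{rad}/|x|$, so $\|W^E\|_{L^\infty}$ grows at most exponentially, and $T_*=\infty$.
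\end{proof}

\appendix

\section{Supporting material}\label{app}

\subsection{Estimates in the half-space}
Let $\Q_N$ and $\Q_D$ be the orthogonal projections in $L^2(\Rm)$ onto gradients, and onto gradients of functions vanishing at $z=0$. Thus $\mathbb P=I-\Q_N$. Let $\Delta_D,\Delta_N$ be the Dirichlet and Neumann Laplacians. By classical elliptic theory, $\Q_{D,N}$ and $\nabla^2\Delta_{D,N}^{-1}$ are bounded on $H^d$ for $d\geq0$, on $W^{j,p}$ for $1<p<\infty$, and on $L^2\cap C^\beta$. On $L^p$ with $p\geq2$ their norms are $O(p)$.

If $\nabla Y\in L^2$ and $Y_3|_{z=0}=0$, reflection shows that $\nabla Y$ is obtained from $\div Y$ and $\curl Y$ by the operators $\nabla^2\Delta^{-1}_{D,N}$. So, in each of these spaces,
\begin{equation}\label{divcurl}
\|\nabla Y\|\lesssim\|\div Y\|+\|\curl Y\| .
\end{equation}
Let $\Q=\Q_D$ or $\Q_N$, and let $\|h\|_{H^{j+3}}$ be small. A Neumann series shows that
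\begin{equation}\label{ell}
\Q Y=Y,\quad\Q(\bM Y)=\Q F\qquad\Longrightarrow\qquad\|Y\|_{W^{j,p}}\lesssim\|F\|_{W^{j,p}} .
\end{equation}
If $\nu$ is smooth and homogeneous of degree $e>0$, a dyadic decomposition gives, for an integer $j>e$,
\begin{equation}\label{poisson}
\|\nu(D)e^{z\Lambda}g\|_{L^p_x}\lesssim\jp z^{-e}\|g\|_{j,p},\qquad1\leq p\leq\infty .
\end{equation}
Finally,
\begin{equation}\label{logineq}
\|\nabla\sv\|_{L^\infty}\lesssim\|W\|_{L^\infty}\log\mathsf R,\qquad\mathsf R=e+\|W\|_{L^2\cap C^\beta}/\|W\|_{L^\infty}.
\end{equation}
To see this, compare $\nabla\sv$ with its average over a ball of radius $\mathsf R^{-1/\beta}$. The difference is $O(\|W\|_{L^\infty})$ by \eqref{divcurl} in $L^2\cap C^\beta$. The average is at most $C\mathsf R^{3/(\beta p)}p\|W\|_{L^p}$, and we take $p=2\log\mathsf R$.

\subsection{Regular maps}

\begin{defi}
A map $\F$ which sends $u$ to a function on $\R^2$ or $\Rm$ is {\it regular} if the following holds for all $j,n\geq0$ and all $p_i\in(1,\infty]$ with $1/p:=\sum_{i=1}^n1/p_i<1$. There is $j'$ such that $\F$ is $C^n$ from a small ball of $H^{j'}$ into $W^{j,\infty}$, and on this ball
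\[
\|d^n\F(u)[g_1,\dots,g_n]\|_{j,p}\lesssim\prod_{i=1}^n\|g_i\|_{j',p_i}.
\]
For $n=0$ this means $\|\F(u)\|_{j,\infty}\lesssim1$.
\end{defi}

If such a map vanishes to order $n$ at $0$, Taylor's formula gives
\begin{equation}\label{taylor}
\|\F(u)\|_{j,p}\lesssim\prod_{i=1}^n\|u\|_{j',p_i}.
\end{equation}
Let $\mathcal K(h)g$ be the physical gradient of the harmonic extension of $g$ to $\{y<h\}$, composed with $\Theta$.

\begin{lemma}\label{lemreg}
Regular maps are preserved by the following operations:
\begin{enumerate}
\item[(i)] sums, products, smooth functions, derivatives, traces, $e^{z\Lambda}$, and multipliers which are either standard symbols or homogeneous of positive degree;
\item[(ii)] $(\F_1,\F_2)\mapsto T_{\kappa(\F_1,\xi)}\F_2$ with $\kappa$ smooth and homogeneous in $\xi$, and the multipliers $\mathfrak B_{\iota\iota'}$ of Lemma \ref{lemE};
\item[(iii)] $(\F_1,\F_2)\mapsto d\F_1[\F_2]$ and $\F_2\mapsto\mathcal K(h)\F_2$, if $\F_2(0)=0$.
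\end{enumerate}
The maps $v_{ir}$, $\Pi_{ir}$, $\V$ and $U$, for irrotational states, are regular.
\end{lemma}

\begin{proof}
Part (i) and the first operation in (iii) follow from the chain rule, H\"older's inequality and \eqref{poisson}. In (ii), the $l$-th piece of $T_\kappa g$ is $\int K_l(x,x')P_lg(x-x')dx'$. The quantity $\int\|K_l(\cdot,x')\|_{L^{p_1}}dx'$ is bounded by $2^{le}$ times $L^{p_1}_x$ norms of $\xi$-derivatives of $\kappa$ on $|\xi|=1$. So $T_\kappa g$ obeys H\"older's inequality in $(\kappa,g)$ with a loss of derivatives. The dyadic pieces of $\mathfrak B_{\iota\iota'}$ with $|\theta|\approx2^{l_1}$ have kernels of $L^1$ norm $O(2^{l_1/2}\jp{2^{l_1}}^C)$, which gives the same conclusion.

Let $\phi$ be the harmonic extension of $g$, composed with $\Theta$. Then $Y=\nabla\phi-\nabla e^{z\Lambda}g$ satisfies
\begin{equation}\label{harm}
\Q_DY=Y,\qquad\Q_D(\bM Y)=-\Q_D\big((\bM-I)\nabla e^{z\Lambda}g\big).
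\end{equation}
The matrix $\bM-I$ and its derivatives are $O(\jp z^{-2})$, and they are bounded in $L^2(\Rm)$. We apply \eqref{ell} with exponent $p$ if $p<\infty$, and with exponent $2$ if $p=\infty$. This gives, for $1<p\leq\infty$,
\[
\|\mathcal K(h)g\|_{j,p}\lesssim\|\nabla e^{z\Lambda}g\|_{j+2,p}\lesssim\|\Lh g\|_{j+3,p}\lesssim\|g\|_{j+4,p}.
\]
The Neumann series shows that $\mathcal K(h)$ depends smoothly on $h$. Differentiating the Dirichlet problem gives
\begin{equation}\label{shape}
d\mathcal K(h)[\dot h]g=(e^{z\Lambda}\dot h)\,J^{-1}\pa_z\mathcal K(h)g-\mathcal K(h)\big(\dot h\,(\mathcal K(h)g)_3|_{z=0}\big).
\end{equation}
By induction, all derivatives of $\mathcal K(h)g$ are built from products and from $\mathcal K(h)$ itself. This proves (iii), and shows that $v_{ir}=\mathcal K(h)\varphi$ is regular. The other maps are obtained from $v_{ir}$ by these operations; in particular $\Pi_{ir}=\mathcal K(h)\big(h+\frac12|v_{ir}|^2|_{z=0}\big)-\frac12\nabla^h|v_{ir}|^2$.
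\end{proof}

\subsection{Linear estimates}

\begin{lemma}\label{lemlin}
Let $c_l=2^{3l/8}+2^l$, let $I=[t_0,t_1]\subset[0,\delta^{-5/4}]$, and let $\Y$ be one of $L^4_{t,x}$, $L^3_tL^6_x$, $\mathcal T$, $\mathcal S_L$. If $(\pa_t+i\Lh)w=G_1+G_2$ on $I$, then
\[
\|P_lw\|_{L^\infty_tL^2_x}+c_l^{-1}\|P_lw\|_{\Y}\lesssim\|P_lw(t_0)\|_{L^2}+c_l\|P_lG_1\|_{L^{4/3}_{t,x}}+\|P_lG_2\|_{L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}
We first consider free waves. Let $\mathcal U(t)=e^{-it\Lh}\tilde P_l$. The Hessian of $|\xi|^{1/2}$ is nondegenerate, so stationary phase, scaling and interpolation give
\begin{equation}\label{disp}
\|\mathcal U(t)\mathcal U(t')^*\|_{L^1\to L^\infty}\lesssim2^{3l/2}|t-t'|^{-1},\qquad\|\mathcal U(t)\mathcal U(t')^*\|_{L^{4/3}\to L^4}\lesssim2^{3l/4}|t-t'|^{-1/2}.
\end{equation}
The bounds in $L^4_{t,x}$ and $L^3_tL^6_x$ are the usual Strichartz estimates \cite{KT}.

{\it The norm $\mathcal T$}. By $TT^*$ and Schur's test, it suffices to integrate in $t'$ the modulus of the kernel of $\mathcal U(t)\mathcal U(t')^*$ at the point $\mathsf x(t)-\mathsf x(t')$. If $2^l\delta\ll1$, the curve is much slower than the group velocity $2^{-l/2}$. The kernel is then $O(2^{2l}\jp{2^{l/2}(t-t')}^{-2})$ by nonstationary phase, and the integral is $O(2^{3l/2})$. Otherwise we bound the kernel by $\min(2^{2l},2^{3l/2}|t-t'|^{-1})$, and the integral is at most $C2^{3l/2}\log(2^l/\delta)\lesssim2^{2l}$.

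{\it The norm $\mathcal S_L$}. By the duality between sums and intersections, it suffices to prove
\begin{equation}\label{dual}
\Big\|\int\mathcal U(t)^*g(t)\,dt\Big\|_{L^2}^2\lesssim c_l^2\Big(L\|g\|_{L^2_tL^1_x}^2+2^{-L}\|g\|_{L^2_tL^1_x}\|g\|_{L^{4/3}_{t,x}}\Big).
\end{equation}
Let $\mathsf a(t)=\|g(t)\|_{L^1}$ and $\mathsf b(t)=\|g(t)\|_{L^{4/3}}$, and let $\varrho=(\mathsf a/\mathsf b)^4$ where $g(t)\neq0$. By \eqref{disp}, the left side of \eqref{dual} is at most $Cc_l^2\iint\mathsf k(t,t')\mathsf a(t)\mathsf a(t')\,dt\,dt'$, with
\[
\mathsf k(t,t')=\min\Big\{|t-t'|^{-1},\ |t-t'|^{-1/2}\big(\varrho(t)\varrho(t')\big)^{-1/4}\Big\}.
\]
In the region $|t-t'|\geq2^{4L}\varrho(t')$ we have $\mathsf a(t')\leq2^{-L}|t-t'|^{1/4}\mathsf b(t')$. By the Hardy--Littlewood--Sobolev inequality, this region contributes at most
\[
2^{-L}\iint\frac{\mathsf a(t)\mathsf b(t')}{|t-t'|^{3/4}}\,dt\,dt'\lesssim2^{-L}\|\mathsf a\|_{L^2}\|\mathsf b\|_{L^{4/3}}.
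\]
The region $|t-t'|\geq2^{4L}\varrho(t)$ is symmetric. In the remaining region $\varrho(t')^{-1/4}\leq2^L|t-t'|^{-1/4}$. So, for each $t$, the integral of $\mathsf k$ in $t'$ over this region is at most
\[
2\int_0^{2^{4L}\varrho(t)}\min\Big\{1,\ 2^L\big(t''/\varrho(t)\big)^{1/4}\Big\}\frac{dt''}{t''}\lesssim L .
\]
Both the region and the kernel are symmetric, and Schur's test proves \eqref{dual}.

{\it The Duhamel terms}. The term with $G_2$ is bounded by Minkowski's inequality. For $G_1$ we use the argument of Christ and Kiselev \cite{CK}. By the dual $L^4_{t,x}$ estimate, the part of $G_1$ supported in a time interval $I'$ generates, after $I'$, a free wave of $L^2$ norm $O(c_l\|P_lG_1\|_{L^{4/3}_{t,x}(I')})$. This gives the bound in $L^\infty_tL^2_x$.

Now bisect $I$ repeatedly with respect to the measure $\|P_lG_1(t)\|_{L^{4/3}}^{4/3}dt$. The Duhamel integral is the sum, over all intervals of all generations, of the effect of the left half on the right half. Each norm $\Y$ is monotone in $|g|$, and satisfies $\|\sum g_i\|_\Y^2\lesssim\sum\|g_i\|_\Y^2$ for functions supported in disjoint time intervals. So the $n$-th generation contributes $O(2^{n/2}2^{-3n/4}c_l^2\|P_lG_1\|_{L^{4/3}_{t,x}})$, which is summable.
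\end{proof}

\begin{thebibliography}{99}

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily. On the Cauchy problem for gravity water waves. {\em Invent. Math.} 198 (2014), 71--163.

\bibitem{AM} T. Alazard and G. M\'etivier. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. {\em Comm. Partial Differential Equations} 34 (2009), 1632--1704.

\bibitem{Al} S. Alinhac. The null condition for quasilinear wave equations in two space dimensions I. {\em Invent. Math.} 145 (2001), 597--618.

\bibitem{AnMc} D. G. Andrews and M. E. McIntyre. An exact theory of nonlinear waves on a Lagrangian-mean flow. {\em J. Fluid Mech.} 89 (1978), 609--646.

\bibitem{BKM} J. T. Beale, T. Kato and A. Majda. Remarks on the breakdown of smooth solutions for the 3-D Euler equations. {\em Comm. Math. Phys.} 94 (1984), 61--66.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. {\em J. Funct. Anal.} 179 (2001), 409--425.

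\bibitem{CS} D. Coutand and S. Shkoller. Well-posedness of the free-surface incompressible Euler equations with or without surface tension. {\em J. Amer. Math. Soc.} 20 (2007), 829--930.

\bibitem{CrLe} A. D. D. Craik and S. Leibovich. A rational model for Langmuir circulations. {\em J. Fluid Mech.} 73 (1976), 401--426.

\bibitem{Da} R. Danchin. Axisymmetric incompressible flows with bounded vorticity. {\em Russian Math. Surveys} 62 (2007), 475--496.

\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader and F. Pusateri. Global solutions of the gravity-capillary water-wave system in three dimensions. {\em Acta Math.} 219 (2017), 213--402.

\bibitem{GMS} P. Germain, N. Masmoudi and J. Shatah. Global solutions for the gravity water waves equation in dimension 3. {\em Ann. of Math.} 175 (2012), 691--754.

\bibitem{Gin} D. Ginsberg. On the lifespan of three-dimensional gravity water waves with vorticity. {\em arXiv:1812.01583}.

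\bibitem{GP} D. Ginsberg and F. Pusateri. Long time regularity for 3d gravity waves with vorticity. {\em arXiv:2401.10096}.

\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru and T. K. Wong. Long time solutions for a Burgers--Hilbert equation via a modified energy method. {\em Proc. Amer. Math. Soc.} 143 (2015), 3407--3412.

\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru. Rough global solutions for 3D gravity waves with nonlocalized data. {\em arXiv:2611.36584}.

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru and M. A. Taylor. Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. {\em arXiv:2309.05625}.

\bibitem{IoLie} A. D. Ionescu and V. Lie. Long term regularity of the one-fluid Euler--Maxwell system in 3D with vorticity. {\em Adv. Math.} 325 (2018), 719--769.

\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. {\em Amer. J. Math.} 120 (1998), 955--980.

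\bibitem{Li} H. Lindblad. Well-posedness for the motion of an incompressible liquid with free surface boundary. {\em Ann. of Math.} 162 (2005), 109--194.

\bibitem{Mel} B. Melinand. Rigid lid limit in shallow water over a flat bottom. {\em arXiv:2312.09605}.

\bibitem{Mes} B. M\'esognon-Gireau. The singular limit of the water-waves equations in the rigid lid regime. {\em arXiv:1512.02424}.

\bibitem{Met} G. M\'etivier. {\em Para-differential calculus and applications to the Cauchy problem for nonlinear systems}. Edizioni della Normale, Pisa, 2008.

\bibitem{MS} S. J. Montgomery-Smith. Time decay for the bounded mean oscillation of solutions of the Schr\"odinger and wave equations. {\em Duke Math. J.} 91 (1998), 393--408.

\bibitem{ShZ} J. Shatah and C. Zeng. Local well-posedness for fluid interface problems. {\em Arch. Ration. Mech. Anal.} 199 (2011), 653--705.

\bibitem{Sun} C. Sun. Large time existence of Euler--Korteweg equations and two-fluid Euler--Maxwell equations with vorticity. {\em Nonlinear Anal.} 207 (2021), 112273.

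\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao and Y. Zheng. Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary. {\em Mem. Amer. Math. Soc.} 270 (2021), no. 1318.

\bibitem{Wu} S. Wu. Global wellposedness of the 3-D full water wave problem. {\em Invent. Math.} 184 (2011), 125--220.

\bibitem{ZZ} P. Zhang and Z. Zhang. On the free boundary problem of three-dimensional incompressible Euler equations. {\em Comm. Pure Appl. Math.} 61 (2008), 877--940.

\bibitem{Zh1} F. Zheng. Long-term regularity of 3D gravity water waves. {\em Comm. Pure Appl. Math.} 75 (2022), 1074--1180.

\bibitem{Zh2} F. Zheng. Finite-time blowup of the Euler equation without forcing (an exposition of a construction of OpenAI). {\em arXiv:2610.02509}.

\end{thebibliography}
\end{document}
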